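\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\fS}{\mathfrak S}\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}\newcommand{\fe}{\mathfrak e}
\newcommand{\bT}{\mathbf T}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}\newcommand{\Ht}{\mathrm{Ht}}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Spec}{\operatorname{Spec}}

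\title[Crystalline representations in higher alcoves]{Reductions and deformation rings of crystalline representations in higher alcoves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\Q_p$ be unramified. We study $n$-dimensional crystalline representations of $G_K$ for which the differences of the Hodge--Tate weights are smaller than $(p-1)\delta$ and at distance at least $\delta$ from $p\Z$. The case $\delta=1$ is the Fontaine--Laffaille range, and in general the weights can be of order $p^2/n$. We classify the lattices in these representations and describe their reductions. Every crystalline deformation ring in this range is, up to formal variables, a completed local ring of an explicit degeneration of the flag variety. For semisimple residual representations it is zero or a domain. The bound on the weights is sharp.
\end{abstract}
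\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K/\Q_p$ be unramified of degree $f$. Let $F$ be a finite extension of $\Q_p$ containing $K$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We consider crystalline representations of $G_K$ of dimension $n\ge2$ with Hodge--Tate weights $\lambda=(\lambda_{j,a})$, where $j\in\Z/f$ labels the embeddings of $K$ and $1\le a\le n$. We want to describe their reductions, and the framed crystalline deformation ring $R^\lambda_{\bar\rho}$ of a representation $\bar\rho:G_K\to\GL_n(\F)$. We assume that for some integer $\delta\ge1$, all $j$ and all $a\ne b$,
\begin{equation}\label{hyp}
\operatorname{dist}(\lambda_{j,a}-\lambda_{j,b},\,p\Z)\ge\delta,\qquad |\lambda_{j,a}-\lambda_{j,b}|<(p-1)\delta .
\end{equation}

\begin{thm}\label{A}
Assume \eqref{hyp}. If $\bar\rho$ is semisimple, then $R^\lambda_{\bar\rho}$ is zero or a domain.
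\end{thm}

For $\delta=1$ this follows from Fontaine--Laffaille theory \cite{FL}, \cite[\S2.4.1]{CHT}. Liu \cite{Liu21} treated $K=\Q_p$, $n=3$, irreducible $\bar\rho$, and weights $(0,r,s)$ with $2\le r\le p-2$ and $p+2\le s\le r+p-2$. These weights satisfy \eqref{hyp} with $\delta=2$. For any $n\ge3$, condition \eqref{hyp} holds for all $p$-restricted weights whose differences are at distance at least $n-1$ from $p\Z$. It also allows weights of size about $p^2/n$.

Theorem \ref{A} says that any two crystalline lifts of $\bar\rho$ of weight $\lambda$ connect, which is the condition needed at $p$ in the automorphy lifting theorem \cite[Thm.~2.3.1]{BLGGT}. For every $\delta\le p/2$ it becomes false if equality is allowed in the second part of \eqref{hyp}; see \S\ref{examples}.

We deduce Theorem \ref{A} from a description of $R^\lambda_{\bar\rho}$ for all $\bar\rho$. After a twist, $0\le\lambda_{j,a}\le h:=(p-1)\delta-1$. A \emph{matrix} will mean an $f$-tuple of $n\times n$ matrices. We view $\lambda$ as a diagonal matrix and put $\lambda'_j=\lambda_{j-1}$. Let $G=\GL_n^f$, let $\bT$ be its diagonal torus, and let $B$ be the Borel subgroup of matrices whose $(a,b)$-entry vanishes when $\lambda_a<\lambda_b$. Put
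\[
E=u+p,\qquad \nu=1+u^p/p,\qquad \cA^u_X=u^\lambda X\nu^{-\lambda'},\qquad \cA^E_X=E^\lambda X\nu^{-\lambda'} .
\]
Let $\Gr$ be the projective $\cO$-scheme of $f$-tuples of $u$-stable lattices of row vectors between $u^h\cO[\![u]\!]^n$ and $\cO[\![u]\!]^n$. Sending $X$ to the row span $L_X$ of $\cA^u_X$ embeds $(B\backslash G)_F$ in $\Gr_F$. The \emph{local model} $M$ is the Zariski closure of the image in $\Gr$.

\begin{thm}\label{B}
Assume \eqref{hyp} and put $N=fn(n+1)/2$. If $R^\lambda_{\bar\rho}\neq0$, there are a point $x\in M(\F)$ and an isomorphism
\[
R^\lambda_{\bar\rho}[\![t_1,\dots,t_N]\!]\simeq\widehat\cO_{M,x}[\![t_1,\dots,t_{N+n^2}]\!].
\]
Every $x\in M(\F)$ occurs. If $\bar\rho$ is semisimple and $F$ is large enough, $x$ can be taken to be fixed by $\bT$.
\end{thm}

The model also computes reductions. For $X\in G(F)$, let $D_X$ be the filtered $\varphi$-module with a basis $e=(e_{j,a})$ such that $\mathrm{Fil}^i$ is spanned by the $e_{j,a}$ with $\lambda_{j,a}\ge i$, and $\varphi(e)=eXp^{\lambda'}$. A monomial Frobenius matrix $m$ in characteristic $p$ defines a sum $\bar\rho(m)$ of induced characters, recalled in \S\ref{semisimple}.

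\begin{thm}\label{C}
Assume \eqref{hyp} with $\delta\ge2$.
\begin{enumerate}
\item Let $X\in G(F)$. Suppose that $Y\equiv1\bmod\varpi p^{\delta-1}$ is a matrix over $\cO\langle u/p\rangle$ such that $A^0=Y\cA^u_X$ and $u^h(A^0)^{-1}$ have entries in $\cO[\![u]\!]$. Then $D_X=D^*_{\rm cris}(V)$ for a crystalline $V$. This $V$ has a $G_K$-stable lattice whose Kisin module modulo $\varpi$ has Frobenius matrix $A^0\bmod\varpi$.
\item After enlarging $F$, every crystalline representation of weight $\lambda$ arises in this way with $A^0\bmod\varpi$ monomial.
\item The semisimplified reductions that occur are exactly the $\bar\rho(u^\kappa w)$, where $w\in G(\overline\F)$ is monomial, $\kappa\equiv\lambda\bmod p$, and the row span of $u^\kappa w$ lies in $M(\overline\F)$.
\end{enumerate}
\end{thm}

Theorem \ref{C} parametrizes the representations with a given reduction. We do not give a closed formula for passing from an arbitrary basis of $D^*_{\rm cris}(V)$ to one as in (1).

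The local models of Le--Le Hung--Levin--Morra \cite{LLHLM} concern generic tame types and weights well below $p$. For crystalline representations, the models and resolutions of Bartlett \cite{Bar}, Bartlett--Le Hung--Levin \cite{BLHL} and Pham--Yin \cite{PY} allow ramified $K$, but require weights that differ by at most $p$. Bhatt--Gee--Kisin \cite{BGK} give necessary conditions on reductions in all weights. We know of no earlier local model for crystalline deformation rings of $\GL_n$, $n\geq 3$, in higher alcoves.

Our starting point is the strategy of \cite{BL,BLL,Liu21}: write Frobenius explicitly on a small disc, where its matrix is $\cA^E_X$, and descend to $\cO[\![u]\!]$. The replacement of $E$ by $u$ is close to the modification at $u=0$ that yields $\mu_p$-equivariance in \cite{BGK}. We show by a factorization on the circle $|u|=|p|$ that $\cA^E_X$ and $\cA^u_X$ satisfy \emph{equivalent} integrality conditions. This gives Theorem \ref{B} without any approximation theorem. For Theorem \ref{A} we use a contracting torus action and a dimension count, both modelled on \cite{LLHLM}. A minimum principle replaces the spreading-out argument used there, and this is why \eqref{hyp} is the only genericity condition.

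\subsection{Notations}
For $\delta=1$ the scheme $M$ is the flag scheme, and Theorems \ref{A} and \ref{B} follow from \cite[\S2.4.1]{CHT}. \emph{From now on $\delta\ge2$.} Then $n\delta\le p$, so $p\ge5$, $\delta\le(p-1)/2$ and $h<p^2/2$.

We write $\Mat$ for the ring of matrices and usually drop the index $j$. The embeddings are numbered so that Frobenius acts by $\varphi(C)_j(u)=C_{j-1}(u^p)$. We put $Z*_\varphi A=ZA\varphi(Z)^{-1}$. Weights are the jumps of the filtration on $D^*_{\rm cris}(V)=D_{\rm cris}(V^\vee)$. The ring $R^\lambda_{\bar\rho}$ is the reduced $p$-torsion free quotient of the universal lifting ring constructed in \cite{Kis08}. We denote by $G_\infty$ the Galois group of the field generated over $K$ by a compatible system of $p$-power roots of $-p$.

A \emph{coefficient ring} $(\Lambda,\fm)$ is a reduced local finite flat $\cO$-algebra. The letter $\xi$ stands for $u$ or $E$. The rings
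\[
\fS=\Lambda[\![\xi]\!]\ \subset\ S=\Big\{\sum a_k\xi^k: p^{\lfloor k/p\rfloor}a_k\in\Lambda\Big\}\ \subset\ \cR=\Lambda\langle\xi/p\rangle
\]
do not depend on the choice of $\xi$. Let $\Ht^\xi$ be the set of $A\in\Mat(\fS)$ with $\xi^hA^{-1}\in\Mat(\fS)$. Taking row spans identifies $G(\fS)\backslash\Ht^u$ with $\Gr(\Lambda)$. A matrix is \emph{homogeneous} if it is $u^\lambda$ times a matrix of Laurent series in $u^p$.

\section{The local model and its integral points}

In this section we find, for each point of $M(\Lambda)$, a representative $X$ such that $\cA^u_X$ is close to an integral matrix.

\subsection{Some groups}
For an ideal $I\subset\Lambda$ put $\cK_I=1+p^{\delta-1}I\,\Mat(\cR)$. This is a normal subgroup of $G(\cR)$. We write $\cK=\cK_\Lambda$ and $\cH=G(\fS)\cK$. Define
\begin{align*}
\cG(\Lambda)&=\{X\in G(\Lambda[1/p]):\ Y\cA^u_X\in\Ht^u\text{ for some }Y\in\cK\},\\
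\cB(\Lambda)&=\{b\in B(\Lambda[1/p]):\ p^\lambda bp^{-\lambda}\in B(\Lambda)\text{ is diagonal modulo }p^{\delta-1}\}.
\end{align*}
Using $\cH$ in place of $\cK$ gives the same set $\cG(\Lambda)$. The functor $\cB$ is given by a smooth affine group scheme of relative dimension $N$.

We call a power series matrix in $\xi$ \emph{normalized} if its constant term is $1$ and, whenever $\lambda_a>\lambda_b$, the coefficient of $\xi^{\lambda_a-\lambda_b}$ in its $(a,b)$-entry is zero.

\begin{lemma}\label{groups}
\begin{enumerate}
\item For $b\in B(\Lambda[1/p])$, we have $\xi^\lambda b\xi^{-\lambda}\in\cH$ if and only if $b\in\cB(\Lambda)$.
\item If $Y\in G(\Lambda[1/p][\![\xi]\!])$ has diagonal constant term, then $Y\xi^\lambda b^{-1}\xi^{-\lambda}$ is normalized for some $b\in B(\Lambda[1/p])$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The entries of an element of $\cH$ and of its inverse lie in $\fS+p^{\delta-1}\cR$. So their constant terms are integral, and their coefficients of $\xi^k$ lie in $p^{\delta-1-k}\Lambda$ for $k\ge\delta$. This gives one implication. If $b\in\cB(\Lambda)$, then $\xi^\lambda b\xi^{-\lambda}\in\bT(\Lambda)\cK$.

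(2) Rescale the columns so that the constant term is $1$. In column $c$, remove the unwanted coefficients by adding multiples of $\xi^{\lambda_a-\lambda_c}$ times column $a$, in increasing order of $\lambda_a$.
\end{proof}

\subsection{A differential equation}

\begin{lemma}\label{ode}
Let $\Omega=\lambda+\sum_{i\ge\delta}\Omega_i\xi^i\in\Mat(S)$. Let $Y\in G(\Lambda[1/p][\![\xi]\!])$ be a normalized solution of $\xi\partial_\xi Y=\Omega Y-Y\lambda$. Then $Y\in\cK$. If $\Omega_\delta$ is diagonal modulo $\fm$, then $Y\in\cK_\fm$.
\end{lemma}
\begin{proof}
Write $Y=\sum Y_k\xi^k$. The equation reads
\[
(k-\lambda_a+\lambda_b)(Y_k)_{ab}=\sum_{i\ge\delta}(\Omega_iY_{k-i})_{ab},
\]
and $(Y_k)_{ab}=0$ if $k>0$ and the factor on the left vanishes. So $Y_k=0$ for $0<k<\delta$. In general an entry in column $b$ of $p^kY_k$ is a sum of terms indexed by chains $0=k_0<\dots<k_l=k$ and rows $a_1,\dots,a_l$. A step of length $i=k_m-k_{m-1}\ge\delta$ contributes an entry of $p^i\Omega_i$ divided by the nonzero integer $k_m-\lambda_{a_m}+\lambda_b\in[-h,k+h]$.

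If that integer is not divisible by $p^2$, the contribution lies in $p^{g(i)}\Lambda$, where $g(i)=i-\lfloor i/p\rfloor-1$. We have $g(\delta)=\delta-1$, $g(i)\ge\delta$ for $i>\delta$, and $g(i)\ge i/2$ for all $i\geq2$. Hence, as long as $k+h<p^2$, the matrix $p^kY_k$ is divisible by $p^{\delta-1}$ for $k=\delta$ and by $p^\delta$ for $k>\delta$.

Now let $k+h\ge p^2$, so that $k>p^2/2$. For a fixed row $a$, the divisors occurring in a chain are distinct. So divisors divisible by $p^2$ cause an additional loss of valuation at most
\[
n\sum_{r\ge2}\frac{k+h}{p^r}\le\frac{k+h}{\delta(p-1)}<\frac k8+1 .
\]
Thus $p^kY_k$ is divisible by a power of $p$ with exponent at least $3k/8-1$. This is at least $\delta$ and tends to infinity, so $Y\in\cK$.

Finally, the diagonal entries of $Y_\delta$ are those of $\Omega_\delta$ divided by the unit $\delta$. If the other entries of $\Omega_\delta$ lie in $\fm$, then $p^\delta Y_\delta$ has entries in $p^{\delta-1}\fm$, and $Y\in\cK_\fm$.
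\end{proof}

\subsection{Integral points}
If $X\in\cG(\Lambda)$, then the row span of $Y\cA^u_X\in\Ht^u$ is $L_X\cap\fS^n$. It is a point of $M(\Lambda)$.

\begin{prop}\label{points}
Let $L\in M(\Lambda)$.
\begin{enumerate}
\item $L$ is the row span of a homogeneous $A^0\in\Ht^u$. Every homogeneous basis of $L/\fm L$ lifts to such a matrix.
\item For each such $A^0$ there are $X\in\cG(\Lambda)$ and $Y\in\cK$ with $A^0=Y\cA^u_X$. If $A^0$ is monomial modulo $\fm$, one can take $Y\in\cK_\fm$.
\item The fibre of $\cG(\Lambda)\to M(\Lambda)$ over $L$ is a torsor under $\cB(\Lambda)$, acting by left multiplication.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\Lambda[1/p]$ is a product of fields, $L=L_X\cap\fS^n$ for some $X\in G(\Lambda[1/p])$. Grade power series by the exponent of $u$ modulo $p$. Then $L_X$ and $L$ are graded. The nonzero graded pieces of $L/uL$ are free of rank one and lie in the distinct degrees $\lambda_a$, as one sees after inverting $p$. Lifting generators gives (1).

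Write $A^0=Y\cA^u_X$ with $Y\in G(\Lambda[1/p][\![u]\!])$. Both $A^0$ and $\cA^u_X$ are homogeneous, so the exponents in the $(a,b)$-entry of $Y$ are congruent to $\lambda_a-\lambda_b$. Hence $Y$ is a constant diagonal matrix modulo $u^\delta$. By Lemma \ref{groups}(2), after replacing $X$ by some $bX$ we may assume that $Y$ is normalized.

Put $\Omega=(u\partial_uY+Y\lambda)Y^{-1}$, so that $\Omega\equiv\lambda\bmod u^\delta$. Differentiating $A^0=Y\cA^u_X$ gives
\[
\nu(\Omega-\lambda)=(p+u^p)\,\frac{u\partial_uA^0-\lambda A^0}{p}\,(A^0)^{-1}+u^pA^0\lambda'(A^0)^{-1}.
\]
By homogeneity $u\partial_uA^0-\lambda A^0$ is divisible by $p$. So the right side has entries in $\Lambda(\!(u)\!)$, and hence in $u^\delta\fS$. If $A^0$ is monomial modulo $\fm$, the right side is diagonal modulo $\fm$. Since $\nu^{-1}\in S$, Lemma \ref{ode} gives (2).

Two bases of $L$ differ by an element of $G(\fS)$. So for $X\in\cG(\Lambda)$ and $b\in B(\Lambda[1/p])$, we have $bX\in\cG(\Lambda)$ if and only if $u^\lambda bu^{-\lambda}\in\cH$. Now (3) follows from Lemma \ref{groups}(1).
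\end{proof}

\section{Descent to Kisin modules}

In this section we show that $\cG(\Lambda)$ parametrizes crystalline lattices together with suitable bases of their filtered $\varphi$-modules.

\subsection{Summary of Kisin's theory}
We use the following facts. The action of $\Lambda$ is carried along by functoriality. Let $A_{\max}$ be the $p$-adic completion of $A_{\inf}[u/p]$.

\begin{itemize}
\item[(K1)] To $D_X$ is attached a $\varphi$-module $\cM(D_X)\supset D_X$ over the open unit disc. Over the disc $|u|\le|p|$ it has the basis $eE^{-\lambda}$, in which Frobenius has matrix $\cA^E_X$. See \cite[\S1.2]{Kis06} and \cite[Ex.~2.9]{BLL}.
\item[(K2)] $D_X$ equals $D^*_{\rm cris}(V)$ for a crystalline $V$ if and only if $\cM(D_X)$ descends to a Kisin module $\fM$. In that case $\fM[1/p]\subset\cM(D_X)$ is unique. The descents have height at most $h$, and correspond to the $G_\infty$-stable lattices $T\subset V$ through $T^\vee=(\fM\otimes W(\C_p^\flat))^{\varphi=1}$. See \cite[1.3.8, 1.3.13, 2.1.15]{Kis06}. If $\fM$ is free over $\fS$, then $T$ is free over $\Lambda$ and its formation commutes with change of $\Lambda$ \cite[1.2.7]{Kis09}.
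\item[(K3)] If $T$ is $G_K$-stable, the action of $G_K$ on $\fM\otimes W(\C_p^\flat)$ preserves $\fM\otimes A_{\inf}$. The induced action on $\fM\otimes A_{\max}[1/p]$ fixes $D_X$. See \cite[\S3]{Liu10} and \cite[\S7]{BS}.
\end{itemize}

\subsection{Factorization on the circle $|u|=|p|$}
Put $z=u/p$ and let $\cQ$ be the $p$-adic completion of $\Lambda[z,1/z,1/(z+1)]$. By partial fractions $\cQ=\cR\oplus\cQ^-$, where $\cQ^-$ is the closed span of the positive powers of $p/u$ and of $p/E$. It is closed under multiplication.

\begin{lemma}\label{factor}
Let $J\subset\Lambda$ be an ideal.
\begin{enumerate}
\item If $J\subset p\Lambda$, every $g\in1+J\Mat(\cQ)$ is a product $g_+g_-$ with $g_+\in1+J\Mat(\cR)$ and $g_-\in1+J\Mat(\cQ^-)$.
\item Let $A\in\Mat(\fS)$ and $g\in1+J\Mat(\cQ^-)$. If $gA$ has entries in $\cR[1/p]$, then $gA\in A+pJ\Mat(\fS)$. The same holds for $Ag$.
\end{enumerate}
\end{lemma}
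\begin{proof}
(1) Decompose $g=1+y_++y_-$. Then $(1+y_+)^{-1}g(1+y_-)^{-1}$ lies in $1+pJ\Mat(\cQ)$. Repeat and pass to the limit.

(2) For $a\in\fS$ and $k\ge1$, the $\cR$-component of $(p/\xi)^ka$ lies in $p^k\fS$. By assumption $gA$ equals its $\cR$-component.
\end{proof}

\begin{lemma}\label{uE}
We have $\cA^u_X\in\cK_I\Ht^u$ if and only if $\cA^E_X\in\cK_I\Ht^E$. Given one factorization, the other can be chosen so that the factors in $\Ht^u$ and $\Ht^E$ are congruent modulo $p$.
\end{lemma}
\begin{proof}
Both $g_0=(E/u)^\lambda$ and its inverse lie in $1+\Mat(\cQ^-)$, and $\cA^E_X=g_0\cA^u_X$. Suppose that $\cA^u_X=Y^{-1}A^0$ with $Y\in\cK_I$ and $A^0\in\Ht^u$. Factor $g_0Y^{-1}g_0^{-1}=g_+g_-$ with $g_+\in\cK_I$, and put $A=g_+^{-1}\cA^E_X$. Then $A$ and $E^hA^{-1}$ have entries in $\cR[1/p]$, and
\[
A=g_-g_0A^0,\qquad E^hA^{-1}=\big(u^h(A^0)^{-1}\big)\,(E/u)^h(g_-g_0)^{-1}.
\]
By Lemma \ref{factor}(2), $A\in\Ht^E$ and $A\equiv A^0\bmod p$. For the converse, exchange $u$ and $E$.
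\end{proof}

The next lemma is where the exact value of $h$ is used.

\begin{lemma}\label{step}
Let $A\in\Ht^E$ and $W\in\cK_I$. Then $A\varphi(W)=W'A'\varphi(W_0)$, where $W'\in\cK_{pI}$, $A'\in\Ht^E$ and $W_0\in G(\fS)$ satisfy $A'\equiv A\bmod pI$ and $W_0\equiv1\bmod I$.
\end{lemma}
\begin{proof}
Let $W_0$ be the truncation of $W$ to degrees less than $\delta$ in $u$. It lies in $\cK_I\cap G(\fS)$ and is congruent to $1$ modulo $I\fS$. The matrix $W_1=WW_0^{-1}$ lies in $1+p^{\delta-1}Iz^\delta\Mat(\cR)$. We have $\varphi(z)=p^{p-1}z^p$ and $A^{-1}\in p^{-h}\Mat(\cQ)$. Since $\delta-1+(p-1)\delta-h=\delta$,
\[
A\varphi(W_1)A^{-1}\in1+p^\delta I\,\Mat(\cQ).
\]
Factor this matrix as $g_+g_-$, and put $W'=g_+$ and $A'=g_-A=g_+^{-1}A\varphi(W_1)$. Lemma \ref{factor}(2) applies to $A'$ and to $E^h(A')^{-1}=(E^hA^{-1})g_-^{-1}$.
\end{proof}

\begin{prop}\label{descent}
Let $X\in G(\Lambda[1/p])$, and let $I$ be $\Lambda$ or $\fm$. The following are equivalent.
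\begin{itemize}
\item[(a)] $A^0=Y\cA^u_X$ lies in $\Ht^u$ for some $Y\in\cK_I$.
\item[(b)] $A=Z*_\varphi\cA^E_X$ lies in $\Ht^E$ for some $Z\in\cK_I$.
\end{itemize}
Given $Y$ or $Z$, the other can be chosen so that $A^0\equiv A\varphi(C)\bmod p$, where $C\in G(\fS)$ and $C\equiv1\bmod I$.
\end{prop}
\begin{proof}
If (b) holds, then $Z\cA^E_X=A\varphi(Z)$. Lemmas \ref{step} and \ref{uE} give (a) and the congruence.

If (a) holds, Lemma \ref{uE} gives $Z_0\in\cK_I$ with $A_0=Z_0\cA^E_X\in\Ht^E$ and $A_0\equiv A^0\bmod p$. By Lemma \ref{step} we can define $Z_i\in\cK_{p^iI}$ and $A_i\in\Ht^E$ inductively by
\[
A_i\varphi(Z_i^{-1})=Z_{i+1}^{-1}A_{i+1}.
\]
Then $(Z_i\cdots Z_0)*_\varphi\cA^E_X=A_i\varphi(Z_i^{-1})$. Moreover $A_1\equiv A_0\varphi(W_0)\bmod p$ with $W_0\equiv1\bmod I$, and $A_{i+1}\equiv A_i\bmod p^i$ for $i\ge1$. So the products converge to some $Z\in\cK_I$, and the $A_i$ converge to $Z*_\varphi\cA^E_X$. The limit lies in $\Ht^E$ because this set is compact.
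\end{proof}

\subsection{The Galois action}
In the next lemma, $P$ is $\cO_K[\![u]\!]\otimes_{\Z_p}\Lambda$ or $A_{\inf}\otimes_{\Z_p}\Lambda$, and $P'$ is the $p$-adic completion of $P[u/p]$.

\begin{lemma}\label{integral}
Let $A_2$ and $E^hA_1^{-1}$ be $n\times n$ matrices over $P$. Let $W$ be a matrix over $P[1/p]$ with $W=A_2\varphi(W)A_1^{-1}$. If the entries of $W$ lie in $P+p^{\delta-1}P'$, then they lie in $P$.
\end{lemma}
\begin{proof}
Otherwise, choose $r\ge1$ so that $p^rW$ has entries in $P$ and nonzero reduction $\overline W$ modulo $p$. As $p,u$ is a regular sequence, $P\cap p^\delta P'=(p,u)^\delta$. So $u^\delta$ divides $\overline W$. If $u^k$ divides $\overline W$, the equation shows that $u^{pk-h}$ does too. Since $pk-h>k$ for $k\ge\delta$, we get $\overline W=0$, a contradiction.
\end{proof}

\begin{prop}\label{lattice}
Let $X\in\cG(\Lambda)$ and choose $Z\in\cK$ as in Proposition \ref{descent}. Then $D_X=D^*_{\rm cris}(V)$ for a crystalline $V$. The $\fS$-span $\fM_X$ of $\fe=eE^{-\lambda}Z^{-1}$ does not depend on $Z$, and it is the Kisin module of a $G_K$-stable $\Lambda$-free lattice $T_X\subset V$.
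\end{prop}
\begin{proof}
In the basis $\fe$, Frobenius has matrix $A\in\Ht^E$. By (K1), the Kisin module defined by $A$ is isomorphic to $\cM(D_X)$ over $|u|\le|p|$. An isomorphism over $|u|\le r$ with $r\ge|p|$ extends to $|u|\le r^{1/p}$, because both linearized Frobenius maps are bijective away from $u=-p$. So $\fM_X$ is a descent of $\cM(D_X)$, and (K2) provides $V$ and a $G_\infty$-stable lattice $T_X$.

Let $Z'$ be a second choice. Then $Z'Z^{-1}\in\cK$ has entries in $\fS[1/p]$ by (K2). Lemma \ref{integral}, applied to this matrix and its inverse, shows that $Z'Z^{-1}\in G(\fS)$.

Let $g\in G_K$. Apply (K3) to any $G_K$-stable lattice of $V$. By the uniqueness of $\fM_X[1/p]$, we get $g(\fe)=\fe W_g$ with $W_g$ over $(A_{\inf}\otimes\Lambda)[1/p]$. Since $g$ commutes with $\varphi$ and fixes $e$,
\[
W_g=A\varphi(W_g)g(A)^{-1},\qquad W_g=Z\,(E/g(E))^\lambda\,g(Z)^{-1}.
\]
Here $E/g(E)$ is a unit of $A_{\inf}$, and $Z\equiv g(Z)\equiv1$ modulo $p^{\delta-1}$. By Lemma \ref{integral}, $W_g$ is integral. Therefore $T_X$ is $G_K$-stable.
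\end{proof}

\subsection{Classification of lattices}
Let $T$ be a $\Lambda$-free crystalline lattice of weight $\lambda$, and assume that its Kisin module $\fM$ is free over $\fS$, with basis $\fe$. (Proposition \ref{free} will show that this always holds.) Choose a basis $e$ identifying $D^*_{\rm cris}(T[1/p])$ with some $D_X$, $X\in G(\Lambda[1/p])$. By (K1),
\[
\fe=eE^{-\lambda}Z^{-1}\quad\text{with }Z\in G(\cR[1/p]).
\]
We call $e$ \emph{good} if $Z\in\cH$. This condition does not depend on $\fe$. The other choices of $e$ are the $eb^{-1}$ with $b\in B(\Lambda[1/p])$, and they replace $Z$ by $ZE^\lambda b^{-1}E^{-\lambda}$. Put
\[
\Omega=(E\partial_EZ+Z\lambda)Z^{-1}=\sum_{k\ge0}\Omega_kE^k .
\]
It depends only on $\fe$. Part (1) of the next lemma is a variant of the integrality of Kisin's connection; see \cite{GL} and the prismatic proof in \cite[App.~A]{PY}.

\begin{lemma}\label{connection}
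\begin{enumerate}
\item $\Omega\in\Mat(S)$.
\item Let $\eta$ be an endomorphism of $\fM/\varpi$ that is induced by a $G_K$-endomorphism of $T/\varpi$ and has constant matrix in the basis $\fe$. Then this matrix commutes with $\Omega$ modulo $\varpi S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\fS_0=\cO_K[\![u]\!]$ and $S_0=\cO_K[\![u,u^p/p]\!]$. By \cite[Thm.~5.6, \S7]{BS}, $\fM$ is the value on the prism $(\fS_0,(E))$ of a prismatic $F$-crystal $\mathcal E$ with \'etale realization $T^\vee$. Form the square-zero extension $\fS_1=\fS_0\oplus S_0\,du/E$, with $\varphi$ acting on differential forms by pullback. We have
\[
\varphi(du/E)=p\,\nu^{-1}(u^{p-1}E/p)\,du/E\ \in\ pS_0\,du/E .
\]
So $\varphi$ lifts Frobenius, and $(\fS_1,(E))$ is a bounded prism. The maps $a\mapsto a$ and $a\mapsto a+da$ are morphisms of prisms $\fS_0\to\fS_1$, and they agree after projection to $\fS_0$. The crystal property therefore gives a $\Lambda$-linear, $\varphi$-equivariant connection $\nabla:\fM\to\fM\otimes S_0\,du/E$.

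Over $\Lambda[1/p][\![u]\!]$, write $\nabla e=e\omega$. The matrix $\Phi$ of $\varphi$ in the basis $e$ is constant, so $\omega=\Phi\varphi(\omega)\Phi^{-1}$. Comparing orders of vanishing at $u=0$ gives $\omega=0$. Hence $\nabla\fe=-\fe\,\Omega\,du/E$, which proves (1).

Let $\fS^{(1)}$ be the self-coproduct of the prism $\fS_0$. By the equivalence between Galois representations and Laurent $F$-crystals \cite[\S3]{BS}, $\eta$ commutes with the descent isomorphism of $\mathcal E/\varpi$ over $(\fS^{(1)}/p)[1/u]$. The ring $\fS^{(1)}$ is flat over $\fS_0$, so $\fS^{(1)}/p$ has no $u$-torsion, and the commutation already holds over $\fS^{(1)}/p$. Base change along $\fS^{(1)}\to\fS_1$ shows that $\eta$ commutes with $\nabla$ modulo $\varpi$. This gives (2).
\end{proof}

\begin{thm}\label{classification}
The good bases for $T$ form a torsor under $\cB(\Lambda)$. If $e$ is good and $\varphi(e)=eXp^{\lambda'}$, then $X\in\cG(\Lambda)$ and $T=T_X$.
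\end{thm}
\begin{proof}
The matrix $\Omega_0\in\Mat(\Lambda)$ is conjugate to $\lambda$ over $\Lambda[1/p]$. The differences $\lambda_a-\lambda_b$ are units, so we can choose $\fe$ with $\Omega_0=\lambda$. For $0<k<\delta$, the operator $k-\operatorname{ad}\lambda$ is invertible on $\Mat(\Lambda)$. Replacing $\fe$ by $\fe(1+C_kE^k)^{-1}$ adds $(k-\operatorname{ad}\lambda)C_k$ to $\Omega_k$ and leaves the earlier coefficients unchanged. So we can arrange that $\Omega\equiv\lambda\bmod E^\delta$.

The value of $Z$ at $E=0$ now commutes with $\lambda$, so it is diagonal. By Lemma \ref{groups}(2) we can choose $e$ so that $Z$ is normalized as a series in $E$. Lemmas \ref{connection}(1) and \ref{ode} give $Z\in\cK$. Thus a good basis exists, and the good bases form a torsor by Lemma \ref{groups}(1).

If $e$ is good, we can choose $\fe$ with $Z\in\cK$. Then $Z*_\varphi\cA^E_X$ is the Frobenius matrix of $\fM$, so it lies in $\Ht^E$. The last assertion follows from Propositions \ref{descent} and \ref{lattice}.
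\end{proof}

\section{The local model at torus-fixed points}

Let $\epsilon_a$ denote the standard row vectors. The $\bT$-fixed points of $\Gr$ are the lattices $L_\gamma$ spanned by vectors $u^{\gamma_a}\epsilon_a$. Put $d=fn(n-1)/2$. In this section we prove the following.

\begin{thm}\label{unibranch}
If $x\in M(\F)$ is fixed by $\bT$, then $\widehat\cO_{M,x}$ is a domain.
\end{thm}

Let $\cN_\gamma\subset\Gr$ be the open set of lattices complementary to the span of the $u^k\epsilon_b$ with $k<\gamma_b$. Such a lattice has unique generators
\[
g_a=u^{\gamma_a}\epsilon_a+\sum_b\sum_{k<\gamma_b}c_{a,b,k}\,u^k\epsilon_b .
\]
The functions $c_{a,b,k}$ embed $\cN_\gamma$ as a closed subscheme of an affine space, with $L_\gamma$ at the origin.

\subsection{A dimension bound}
Let $\iota_t(X)$ be the row span of $u^\lambda X(1+u^p/t)^{-\lambda'}$, so that $L_X=\iota_p(X)$. Define a linear operator by
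\[
\vartheta_t(u^k\epsilon_b)=\big(\lfloor k/p\rfloor(u^p+t)+\lambda'_bu^p\big)\,u^k\epsilon_b .
\]
For a constant row vector $y$, it multiplies $u^ky(1+u^p/t)^{-\lambda'}$ by $\lfloor k/p\rfloor(u^p+t)$. So $\iota_t(X)$ is $\Z/p$-graded and stable under $\vartheta_t$. Let $\Sigma\subset\Gr_{\overline\F}$ be the closed subscheme of graded $\vartheta_0$-stable lattices. If $t\in\C_p$ and $0<|t|<1$, every $\iota_t(X)$ specializes to a point of $\Sigma$.

\begin{lemma}\label{dimension}
$\dim\Sigma\le d$.
\end{lemma}
\begin{proof}
We follow the count in \cite[\S4.2]{LLHLM}. The action $u^k\epsilon_a\mapsto s^{nk+a}u^k\epsilon_a$ of $\mathbb G_m$ preserves $\Sigma$. It decomposes $\Sigma$ into finitely many pieces, each contracted to some $L_\gamma$. It is enough to bound the tangent space of such a piece at $L_\gamma$.

The piece lies in $\cN_\gamma$. On it, $c_{a,b,k}=0$ unless $k=\gamma_a+pl<\gamma_b$ with $l\ge0$. Then $l<h/p<\delta$. For a tangent vector, write these coordinates as $\varepsilon\,c(a,b,l)$ with $\varepsilon^2=0$. We compute
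\[
\vartheta_0g_a-(\lfloor\gamma_a/p\rfloor+\lambda'_a)u^pg_a=\varepsilon\sum_{b,l}(l+\lambda'_b-\lambda'_a)\,c(a,b,l)\,u^{\gamma_a+p(l+1)}\epsilon_b .
\]
This vector must lie in $\varepsilon L_\gamma$, and $l+\lambda'_b-\lambda'_a$ is a unit by \eqref{hyp}. So $c(a,b,l)=0$ unless $l$ is maximal. At most one coordinate remains for each $j$ and each unordered pair $\{a,b\}$.
\end{proof}

\subsection{Proof of Theorem \ref{unibranch}}
Write $x=L_\gamma$ and $\cN=\cN_\gamma$, and list the coordinates as $c_i$. Let $\mathbb G_m$ act by $s\cdot u^k\epsilon_b=s^{\gamma_b-k}u^k\epsilon_b$. It acts on each $c_i$ with a weight $w_i>0$, and it preserves $\Sigma$. Hence
\begin{equation}\label{cone}
\text{every irreducible component of $\Sigma\cap\cN$ contains the origin.}
\end{equation}
We also have $s\cdot\iota_1(X)=\iota_{s^p}(Xs^\gamma)$.

The map $\iota_1:B\backslash G\to\Gr$ is a closed immersion over $\cO$. So $U=\iota_1^{-1}(\cN)$ is an affine open subscheme of the flag scheme, whose ring is generated by the $c_i$. For $r\ge1$ in $|\C_p^\times|$, consider the affinoid
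\[
U_r=\{y\in U_{\C_p}^{\rm an}:\ |c_i(y)|\le r^{w_i}\text{ for all }i\}.
\]
The action of $s=p^{1/p}$ identifies $\bigcup_{r<|p|^{-1/p}}U_r$ with the set of $\C_p$-points of $M$ that specialize to $x$.

We claim that each nonempty $U_r$ is connected. This holds for $U_1$, which is the generic fibre of a smooth formal scheme with irreducible special fibre. It therefore suffices to show that every connected component $Q$ of $U_r$ meets $U_1$.

The function $\psi=\max(1,\max_i|c_i|^{1/w_i})$ attains its minimum $r_0$ on $Q$ \cite[7.3.4]{BGR}. Suppose that $r_0>1$, and choose $s$ with $|s|=1/r_0$. Then $Q_0=Q\cap U_{r_0}$ is a nonempty union of connected components of $U_{r_0}$. So it is an affinoid of dimension $d$, and the functions $s^{w_i}c_i$ embed it as a closed subspace of a unit polydisc. The induced map on canonical reductions is finite \cite[6.3.5]{BGR}. Its image is therefore a closed subset of affine space of dimension $d$.

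Every closed point of this image is the specialization of a point $s\cdot\iota_1(y)$ with $y\in Q_0$ \cite[7.1.5]{BGR}. Since $|s^p|<1$, the image lies in $\Sigma\cap\cN$. By Lemma \ref{dimension} it contains an irreducible component of $\Sigma\cap\cN$, and by \eqref{cone} it contains the origin. So some $y\in Q_0$ has $|c_i(y)|<r_0^{w_i}$ for all $i$. Then $\psi(y)<r_0$, a contradiction. This proves the claim.

An idempotent of $\widehat\cO_{M,x}[1/p]$ defines an analytic function on each $U_r$ with $r<|p|^{-1/p}$. By the claim it takes the same value at all closed points, so it is $0$ or $1$. The ring $\widehat\cO_{M,x}[1/p]$ is regular, because $M_F$ is smooth and $M$ is excellent. Hence it is a domain. So is its subring $\widehat\cO_{M,x}$. \qed

\section{Residual representations and deformation rings}

\subsection{Uniqueness of the Kisin module modulo $p$}

\begin{lemma}\label{rigid}
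Let $\Lambda_0$ be a finite $\F$-algebra. Let $A_1,A_2$ be homogeneous matrices over $\Lambda_0[\![u]\!]$ such that the $u^hA_i^{-1}$ are integral. Suppose that $W\ne0$ is a matrix over $\Lambda_0(\!(u)\!)$ with $WA_1=A_2\varphi(W)$. Then the exponents in the $(a,b)$-entry of $W$ are congruent to $\lambda_a-\lambda_b$ modulo $p$. Moreover $W$ is integral, and $W(0)$ is diagonal and nonzero.
\end{lemma}
\begin{proof}
The first assertion follows from $W=A_2\varphi(W)A_1^{-1}$. Let $k$ be the least exponent occurring in $W$. This equation gives $k\ge pk-h$, and $\varphi(W)=A_2^{-1}WA_1$ gives $pk\ge k-h$. So $|k|\le h/(p-1)<\delta$. By \eqref{hyp}, the only exponent of absolute value less than $\delta$ that can occur is $0$, on the diagonal.
\end{proof}

The next lemma is the form taken in our range by the $\mu_p$-equivariance theorem of \cite{BGK}.

\begin{lemma}\label{homog}
Let $Z\in\cK$ and $A=Z*_\varphi\cA^E_X\in\Ht^E$. There is $C\in G(\fS)$ such that, modulo $p$, the matrix $C(0)$ is diagonal and $C*_\varphi A$ is homogeneous.
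\end{lemma}
\begin{proof}
Proposition \ref{descent} gives $Y\in\cK$ and $C_1\in G(\fS)$ with $A^0=Y\cA^u_X\equiv A\varphi(C_1)\bmod p$. By Proposition \ref{points}(1), $CA^0$ is homogeneous for some $C\in G(\fS)$. Then $CY$ has diagonal constant term, and $Y(0)\equiv1\bmod p$. Finally $C*_\varphi A\equiv CA^0\varphi(CC_1)^{-1}\bmod p$ is homogeneous.
\end{proof}

We need a standard remark. Let $R$ be a reduced, $p$-torsion free, complete noetherian local $\cO$-algebra with finite residue field. The ideals $I$ for which $R/I$ is a coefficient ring are stable under finite intersections. Their intersection is zero, because $R[1/p]$ is Jacobson. By compactness, $R=\varprojlim R/I$, and every open ideal contains one of these $I$.

\begin{prop}\label{free}
The Kisin module of a $\Lambda$-free crystalline lattice of weight $\lambda$ is free over $\fS$.
\end{prop}
\begin{proof}
We may assume that $\Lambda$ has residue field $\F$. Let $\bar\rho$ be the reduction and put $R=R^\lambda_{\bar\rho}$. By \cite[1.3, 1.5.1, 1.6.4]{Kis08} there is a projective $R$-scheme that parametrizes locally free Kisin modules of height at most $h$ in the \'etale $\varphi$-module of the universal lift. Its map to $\Spec R$ is an isomorphism after inverting $p$. Let $\mathcal L$ be the closure of its generic fibre. It suffices to show that $\mathcal L=\Spec R$.

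Take a point of the closed fibre of $\mathcal L$ with values in a finite local $\F$-algebra $\Lambda_0$. Apply the remark above to the completed local ring of $\mathcal L$ at this point. It shows that the point comes from a crystalline lattice over a coefficient ring whose Kisin module is free. By Theorem \ref{classification} and Lemma \ref{homog}, the corresponding Kisin module over $\Lambda_0$ has a homogeneous Frobenius matrix. By Lemma \ref{rigid}, any two such modules in the same \'etale $\varphi$-module coincide.

So the closed fibre has at most one $\Lambda_0$-point for every $\Lambda_0$, and it equals $\Spec\F$. The proper map $\mathcal L\to\Spec R$ is then a closed immersion. It is dominant and $R$ is reduced, so it is an isomorphism.
\end{proof}

\subsection{The local model theorem}\label{yoneda}
We prove Theorem \ref{B} except for its last sentence. We work with functors on coefficient rings with residue field $\F$. For $R$ as in the remark, with residue field $\F$, the functor $h_R=\operatorname{Hom}(R,-)$ is the filtered colimit of the $h_{R/I}$. So it determines $R$, and it is not a disjoint union of two nonempty subfunctors.

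Suppose that a functor maps to $h_R$, and that the fibres are, functorially in $\Lambda$, torsors under the $\Lambda$-points of a smooth affine group scheme of relative dimension $k$. The fibres over the points $R\to R/I$ form an inverse system of nonempty compact sets. Its limit is nonempty, so there is a functorial section. The functor is therefore a disjoint union of copies of $h_{R[\![t_1,\dots,t_k]\!]}$.

Let $\mathcal F(\Lambda)$ be the set of pairs $(\rho,e)$, where $\rho:G_K\to\GL_n(\Lambda)$ is crystalline of weight $\lambda$ and $e$ is a good basis. By Proposition \ref{free} and Theorem \ref{classification}, $\mathcal F$ is a $\cB$-torsor over $\coprod_{\bar\rho}h_{R^\lambda_{\bar\rho}}$. Hence it is a disjoint union of functors attached to the rings $R^\lambda_{\bar\rho}[\![t_1,\dots,t_N]\!]$.

By Proposition \ref{lattice} and Theorem \ref{classification}, $\mathcal F(\Lambda)$ is also the set of pairs consisting of $X\in\cG(\Lambda)$ and a basis of $T_X$. So $\mathcal F$ is a $\GL_n$-torsor over $\cG$. By Proposition \ref{points}, $\cG$ is a $\cB$-torsor over $\coprod_{x\in M(\F)}h_{\widehat\cO_{M,x}}$. Hence $\mathcal F$ is a disjoint union of functors attached to the rings $\widehat\cO_{M,x}[\![t_1,\dots,t_{N+n^2}]\!]$.

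The two decompositions into indecomposable summands coincide. This gives the isomorphisms in Theorem \ref{B} and shows that every $x$ occurs. For a given $\bar\rho$, one can take for $x$ the specialization of $L_X$, where $X$ comes from any good basis for any lift of $\bar\rho$ to a coefficient ring with residue field $\F$. \qed

\subsection{Semisimple reductions}\label{semisimple}
Semisimple mod $p$ representations of $G_K$ and of $G_\infty$ factor through the same tame quotient, so they correspond under restriction. For a monomial matrix $m$ over $\overline\F(\!(u)\!)$, let $\bar\rho(m)$ correspond to the semisimplification of the $G_\infty$-representation with Frobenius matrix $m$. It depends only on the leading terms of the entries, because factors in $1+u\overline\F[\![u]\!]$ can be removed by a diagonal change of basis. For example, let $K=\Q_p$. A cycle $\varphi(\fe_i)=\alpha_iu^{k_i}\fe_{i+1}$ of length $l$ contributes the induction of $\omega_l^{\sum p^{l-i}k_i}$, twisted by an unramified character determined by $\prod\alpha_i$. Here $\omega_l$ is the fundamental character of level $l$; compare \cite[\S5.1]{Liu21}.

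\begin{prop}\label{monomial}
Let $\rho:G_K\to\GL_n(\cO)$ be crystalline of weight $\lambda$ with semisimple reduction. After enlarging $F$, there are a good basis and $Y\in\cK_\fm$ such that $A^0=Y\cA^u_X\in\Ht^u$ is monomial modulo $\varpi$. Its leading terms have the form $u^\kappa w$ with $\kappa\equiv\lambda\bmod p$.
\end{prop}
\begin{proof}
By the proof of Theorem \ref{classification} and Lemma \ref{homog}, the Kisin module $\fM$ has a basis $\fe$ in which the reduction $\bar A$ of the Frobenius matrix is homogeneous and $\Omega_0\equiv\lambda\bmod\varpi$.

Enlarge $F$ and choose an unramified extension $K'/K$ over which $\bar\rho$ is a sum of $n$ characters. Passing to $K'$ repeats our $f$-tuples periodically and preserves \eqref{hyp}. The projectors onto the characters give orthogonal idempotents $\eta_1,\dots,\eta_n$ of rank one on the \'etale $\varphi$-module over $K'$. By Lemma \ref{rigid} they preserve $\fM/\varpi$. They split each component $\fM_j/\varpi$ into lines $\ell_{j,a}$, which we number so that $\ell_{j,a}$ is spanned by $\fe_{j,a}$ modulo $u$.

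Lemma \ref{rigid} also embeds the endomorphism algebra over $K'$ into the diagonal matrices. So this algebra is commutative, and the $\eta_i$ are all its primitive idempotents. The shift $j\mapsto j+f$ therefore permutes them, and $\ell_{j,a}$ depends only on $j$ modulo $f$.

Replace the reduction of $\fe_{j,a}$ by its projection to $\ell_{j,a}$, and lift the new basis to $\fM$. Modulo $\varpi$, this change of basis is $1$ at $u=0$, and its exponents are as in Lemma \ref{rigid}. So $\bar A$ is now monomial and still homogeneous, and still $\Omega_0\equiv\lambda$. The $\eta_i$ have become the constant diagonal matrix units. By Lemma \ref{connection}(2) over $K'$, $\Omega$ is diagonal modulo $\varpi S$.

Now repeat the proof of Theorem \ref{classification}. Modulo $\varpi$, all changes of $\fe$ made there can be taken diagonal with constant term $1$. So $\bar A$ stays monomial with the same leading terms, and $\Omega_\delta$ is diagonal modulo $\varpi$. Lemma \ref{ode} gives $Z\in\cK_\fm$. Proposition \ref{descent} then gives $Y\in\cK_\fm$ with $A^0\equiv\bar A\bmod\varpi$.
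\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $\bar\rho$ be semisimple with $R^\lambda_{\bar\rho}\ne0$. Enlarging $F$ replaces this ring by a faithfully flat extension, so we may assume that $\bar\rho$ has a lift as in Proposition \ref{monomial}. The specialization $x$ of $L_X$ is the row span of a monomial matrix, so it is fixed by $\bT$. Together with \S\ref{yoneda}, this completes the proof of Theorem \ref{B}. Theorem \ref{A} now follows from Theorem \ref{unibranch}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Part (1) follows from Proposition \ref{descent} with $I=\fm$ and Proposition \ref{lattice}. After enlarging $F$, every representation has a lattice with semisimple reduction. So Proposition \ref{monomial} gives (2), and shows that every reduction is listed in (3).

Conversely, suppose that the row span of $u^\kappa w$ lies in $M(\overline\F)$. As $M$ is flat, this point lifts to $M(\cO)$ after enlarging $F$. By Proposition \ref{points}, $u^\kappa w$ lifts to a matrix $A^0=Y\cA^u_X\in\Ht^u$ with $Y\in\cK_\fm$. Now apply (1).
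\end{proof}

\subsection{Examples}\label{examples}
For the weights considered in \cite{Liu21}, the model can be written down, and no condition on $\bar\rho$ is needed.

\begin{cor}
Let $n=3$ and $\lambda_j=(0,r_j,s_j)$ with $2\le r_j\le p-2$ and $p+2\le s_j\le r_j+p-2$. Up to formal variables, every nonzero $R^\lambda_{\bar\rho}$ is isomorphic to
\[
\cO[\![x_1,y_1,\dots,x_k,y_k]\!]/(x_1y_1-p,\dots,x_ky_k-p)
\]
for some $0\le k\le f$. In particular it is a normal complete intersection domain.
\end{cor}
\begin{proof}
Condition \eqref{hyp} holds with $\delta=2$. The scheme $M$ is a product over $j$, and we describe one factor. Let $X_a$ be the rows of $X$, and let $\ell_1\subset\ell_2\subset F^3$ be the flag spanned by $X_1$ and by $X_1,X_2$. Then $L_X$ is generated by $X_1-(u^p/p)X_1\lambda'$, by $u^rX_2$ and by $u^sF[\![u]\!]^3$. It is determined by the flag together with the line $[p:-\beta]$ in $\ell_1\oplus F^3/\ell_2$, where $\beta:\ell_1\to F^3/\ell_2$ is induced by $\lambda'$. So the factor is the closure of this section in a $\mathbb P^1$-bundle over the flag scheme. This is the blow-up of the ideal $(p,\beta)$.

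In $\mathbb P^2\times\mathbb P^2$ the flag scheme is $\sum x_ay_a=0$, and $\beta=\sum\lambda'_ax_ay_a$. The $\lambda'_a$ are distinct modulo $p$, so $\beta$ cuts out a smooth surface in the special fibre. Hence the blow-up is locally either smooth or given by an equation $\beta t=p$. Apply Theorem \ref{B}.
\end{proof}

As an illustration of Theorem \ref{C}, take $K=\Q_p$ and the Type I family of \cite{Liu21}, with $a,b,c\in\varpi\cO$. Row operations in $\cK_\fm$ transform $\cA^u_X$ into $A^0$, where
\[
X=\begin{pmatrix}a&b&1\\1&c&0\\0&1&0\end{pmatrix},\qquad
A^0=\begin{pmatrix}a&b+b'u^p/p&1\\u^r&cu^r&0\\0&u^s&0\end{pmatrix},\qquad b'=(s-r)b-sac .
\]
For $v_p(b')\ge1$ this recovers the reductions found there. The quantity $b'$ that governs the case distinctions of \cite{Liu21} is the function $-\beta$ above.

Finally we show that \eqref{hyp} is sharp. Let $K=\Q_p$ and $\lambda=(0,(p-1)\delta)$ with $1\le\delta\le p/2$. The first condition in \eqref{hyp} holds, and the second is an equality. Let $\bar\rho$ be a sum of two distinct unramified characters. It has two lifts of weight $\lambda$ that are sums of crystalline characters, according to which character receives the weight $0$.

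The trace of Frobenius on $D^*_{\rm cris}$ is an element of $R^\lambda_{\bar\rho}[1/p]$ \cite[2.5.5]{Kis08}. It is integral at every closed point, so it lies in the normalization of $R^\lambda_{\bar\rho}$. Its values at the two lifts have different residues in $\F$. Hence the normalization is not local, and $R^\lambda_{\bar\rho}$ is not a domain.

\end{document}
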